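\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}

\title{The rigidity of Ricci shrinkers with constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cao conjectured that a Ricci shrinker with constant scalar curvature is a finite quotient of the product of an Einstein manifold and a Gaussian soliton. We prove this in every dimension, with no further assumption, when the scalar curvature is at most $\frac32$. We also prove it for all K\"ahler solitons, shrinking or expanding. The general conjecture, which is not settled here, is reduced to the statement that some open piece of the critical set of the potential is totally geodesic. As an application, we obtain a gap theorem for shrinkers with almost constant scalar curvature on a unit ball.
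\end{abstract}

\tableofcontents

\section{Introduction}

A gradient Ricci soliton $(M^n,g,f)$ is a connected Riemannian manifold with a smooth function $f$ satisfying
\begin{equation}\label{E100}
\Rc+\Hess f=\lambda g
\end{equation}
for a constant $\lambda$. Throughout this article $\lambda\neq0$. A complete soliton with $\lambda=\frac12$ is called a Ricci shrinker, and solitons with $\lambda<0$ are called expanding. Following Petersen-Wylie~\cite{PW}, we call a complete soliton \emph{rigid} if its universal cover is a product $N^k\times\R^{n-k}$, where $N$ is Einstein with constant $\lambda$ and $f$ lifts to $\frac\lambda2|y|^2$, $y\in\R^{n-k}$, up to a constant. The scalar curvature of a rigid soliton is the constant $k\lambda$.

Ricci shrinkers model the singularities of the Ricci flow, and they are classified only up to dimension three. In higher dimensions, one would like at least to recognize the basic models from as little information as possible. Li-Wang~\cite{LW17} showed how much the scalar curvature $R$ can tell in dimension four. An orbifold shrinker on which $R$ has a zero is a flat cone (\cite[Theorem 3.6]{LW17}), and this rigidity underlies their uniform lower bounds for $R$. Their article closes with conjectures on a gap around the round cylinders and on a gap for $R$. Flat spaces and cylinders are the simplest shrinkers with constant $R$, so one is led to ask:

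\textit{Does the scalar curvature alone recognize the cylinders among all Ricci shrinkers?}

\noindent
The expected answer is the following conjecture of H.-D. Cao (cf.~\cite{CZ}).

\begin{conj}\label{cje:Cao}
Every Ricci shrinker with constant scalar curvature is rigid.
\end{conj}

Petersen-Wylie~\cite{PW} proved this under the additional assumption that $0\le\Rc\le\lambda g$, or that all planes containing $\na f$ have nonnegative curvature. Fern\'andez-L\'opez and Garc\'ia-R\'io~\cite{FG} showed that $R=k\lambda$ for an integer $k$. They excluded $k=1$, and settled the case $k=n-1$ and the K\"ahler case in real dimensions four and six. Cheng-Zhou~\cite{CZ} completed dimension four by solving the case $(n,k)=(4,2)$. The cases $(5,2)$ and $(5,3)$ are treated in a series of articles by Li-Ou-Qu-Wu; see~\cite{LOQW} and the references there. For results in higher dimensions under additional hypotheses, and for related rigidity theorems, see Wang-Wu~\cite{WW} and Ou-Wu~\cite{OW}.

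Our first theorem settles the cases $k\le3$ in all dimensions.

\begin{thm}[\textbf{Scalar rigidity of the cylinders}]\label{thm:1}
Let $(M^n,g,f)$ be a Ricci shrinker with constant scalar curvature $R\le\frac32$. Then $(M,g)$ is isometric to $\R^n$, or to a finite quotient of $S^2\times\R^{n-2}$ or $S^3\times\R^{n-3}$.
\end{thm}

Nothing is assumed about the curvature tensor, the entropy or the geometry at infinity. The second theorem holds for every value of $R$ and both signs of $\lambda$.

\begin{thm}[\textbf{Rigidity from the critical set}]\label{thm:2}
Let $(M^n,g,f)$ be a complete gradient Ricci soliton with $\lambda\ne0$ and constant scalar curvature. The critical set $N$ of $f$ is a nonempty minimal submanifold of dimension $k=R/\lambda$. Its intrinsic scalar curvature is
\begin{equation}\label{E101}
R^N=k\lambda+\tfrac12|A|^2,
\end{equation}
where $A$ is the second fundamental form. The soliton is rigid if and only if $A$ vanishes on some nonempty open subset of $N$.
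\end{thm}

\begin{cor}\label{cor:1}
A complete gradient Ricci soliton with $\lambda\neq0$ and constant scalar curvature is rigid in each of the following cases.
\begin{itemize}
\item[(a).] It is K\"ahler.
\item[(b).] $\lambda\Hess f\ge0$ near one critical point of $f$.
\item[(c).] The sectional curvature is nonnegative near one critical point of $f$.
\end{itemize}
\end{cor}

Rigidity of complete K\"ahler shrinkers is also studied by Xu-Zhang~\cite{XZ}, and we claim no priority where the shrinking case of (a) may overlap with that work. The proof given here is local and covers expanding solitons as well.

Combining Theorem~\ref{thm:1} with the known isolation of flat space and of the cylinders, we obtain a gap theorem of the kind sought in~\cite{LW17}. Here $\mu$ denotes Perelman's entropy $\mu(g,1)$.

\begin{cor}[\textbf{Gap theorem}]\label{cor:2}
For any $n\ge4$ and $K>0$ there is an $\epsilon=\epsilon(n,K)>0$ with the following property. Let $(M^n,g,f)$ be a Ricci shrinker with $|\Rm|\le K$ and $\mu\ge-K$, and let $p$ be a minimum point of $f$. If $|R-c|\le\epsilon$ on $B(p,1)$ for some constant $c\le\frac32$, then $(M,g)$ is isometric to one of the models in Theorem~\ref{thm:1}.
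\end{cor}

We do not prove Conjecture~\ref{cje:Cao} in full. Our results leave open the non-K\"ahler shrinkers with $4\le k\le n-2$ whose critical set is not totally geodesic. \\

Let us outline the proofs. They take place in an arbitrarily small neighborhood of $N$. When $R$ is constant, the tubes around $N$ have exactly the Euclidean volume density, and the Ricci curvature vanishes in the radial direction. We expand these two facts along normal geodesics, as in the tube formulas of Gray-Vanhecke (cf.~\cite{Gray}). At second order we find (\ref{E101}). At fourth order, the Bianchi identities and the soliton equation turn all derivatives of curvature into a divergence on $N$. What remains is an identity in the style of Simons~\cite{Simons}, stated in Proposition~\ref{prn:identity}. It involves the Weyl tensor of $N$ through a single term. This term is absent if $k\le3$, and then the identity forces $A=0$.

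If $A=0$, the same identity shows that $N$ is Einstein and that its normal bundle is flat. We can then compare $g$ with the product soliton. Let $h$ be the difference of the two metrics and suppose that it vanishes to a finite order $d$ along $N$. We compute the volume density of the slices parallel to $N$ at order $2d$ in two ways, once from the radial equation and once from the tangential equation. The two answers differ by a positive definite expression in the leading term of $h$. Thus $h$ vanishes to infinite order, and analyticity finishes the proof. \\

Section 2 collects the basic identities. Section 3 contains the identity on the critical set, and Section 4 the comparison with the product. The main theorems are proved in Section 5, and Section 6 lists some remaining questions.

\section{Preliminaries}

We use orthonormal frames and sum over repeated indices. Norms of tensors are the square roots of the sums of the squares of all components. We write $R_{abce}=\la R(e_a,e_b)e_e,e_c\ra$. Then $R_{abab}$ (no summation) is the sectional curvature, $\Rc_{be}=R_{abae}$, and
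\[
(\na_a\na_b-\na_b\na_a)Y_c=R_{abce}Y_e,\qquad \na_aR_{abce}=\na_c\Rc_{be}-\na_e\Rc_{bc}.
\]

We shall use the following known results. The last two are needed only for Corollary~\ref{cor:2}.

\begin{thm}[Ivey~\cite{Ivey}, see also Kotschwar~\cite{Kot}]\label{thm:analytic}
The metric of a Ricci soliton is real analytic in normal coordinates.
\end{thm}

\begin{thm}[Cao-Zhou~\cite{CaoZhou}, Haslhofer-M\"uller~\cite{HM}]\label{thm:growth}
Let $(M^n,g,f)$ be a Ricci shrinker normalized by $R+|\na f|^2=f$. Then $R\geq 0$, $f$ attains its minimum at some point $p$, and
\[
\tfrac14\big(d(x,p)-5n\big)_+^2\le f(x)\le\tfrac14\big(d(x,p)+\sqrt{2n}\big)^2,\qquad |B(p,r)|\le C(n)r^n.
\]
If $\mu\ge-K$, then $|B(p,1)|\ge c(n,K)>0$.
\end{thm}

\begin{thm}[Yokota~\cite{Yokota}, see also {\cite[Theorem 3]{LW20}}]\label{thm:Yokota}
For every non-flat Ricci shrinker normalized as above, $\mu=\log\int_M(4\pi)^{-n/2}e^{-f}dv$ is less than $-\delta(n)<0$.
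\end{thm}

\begin{thm}[Colding-Minicozzi~\cite{CM}, Li-Zhang~\cite{LZ}]\label{thm:isolated}
Suppose that a sequence of $n$-dimensional Ricci shrinkers, based at minimum points of their potentials, converges in the pointed-Gromov-Hausdorff topology to a smooth finite quotient of $S^k\times\R^{n-k}$, $2\le k<n$. Then all but finitely many of them are isometric to the limit.
\end{thm}

From now until the end of Section 4, $(M,g,f)$ is a soliton with constant scalar curvature, not necessarily complete. On any soliton, $R+|\na f|^2-2\lambda f$ is constant. So after adding a constant to $f$ we have $|\na f|^2=2\lambda f$. We set
\[
F=f/\lambda,\qquad X=\na F,\qquad Q=\Hess F,\qquad m=n-R/\lambda .
\]

\begin{lem}\label{lma:basic}
The following identities hold.
\begin{align}
&|X|^2=2F,\qquad QX=X,\qquad \Rc=\lambda(g-Q),\qquad \Rc(X)=0,\label{E201}\\
&\na_XQ=Q-Q^2-R(\cdot,X)X,\label{E202}\\
&\tr Q=\tr Q^2=m,\label{E203}\\
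&\na_aR_{abce}=\lambda X_aR_{abce}.\label{E204}
\end{align}
\end{lem}

\begin{proof}
The first identity in (\ref{E201}) is the normalization and the second is its derivative. The third is (\ref{E100}), and the fourth follows. Differentiating $\na_XX=X$ gives (\ref{E202}). The trace of (\ref{E100}) gives $\tr Q=m$, and then the trace of (\ref{E202}) gives $\tr Q^2=m$. Finally,
\[
\na_aR_{abce}=-\lambda(\na_c\na_eX_b-\na_e\na_cX_b)=-\lambda R_{ceba}X_a,
\]
which is (\ref{E204}).
\end{proof}

The next lemma is well known (cf.~\cite{FG}). We include the short proof.

\begin{lem}\label{lma:critical}
The critical set $N=\{F=0\}$ is nonempty if $M$ is complete. If it is nonempty, it is a submanifold of dimension $k=n-m=R/\lambda$. Along $N$, the tensor $Q$ is the orthogonal projection $\Pi$ onto the normal space. Near $N$ we have $F=\rho^2/2$ and $X=\rho\,\partial_\rho$, where $\rho$ is the distance to $N$.
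\end{lem}

\begin{proof}
At $p\in N$, (\ref{E202}) and (\ref{E203}) show that $Q$ is an orthogonal projection of rank $m$. Choose vector fields $E_1,\dots,E_m$ which form a basis of its image at $p$. Near $p$, the equations $\la X,E_\alpha\ra=0$ define a $k$-dimensional submanifold containing $N$ and tangent to $\ker Q(p)$. If $X$ were nonzero at points of this submanifold tending to $p$, a limit of $X/|X|$ would be a unit vector in $\ker Q(p)$ fixed by $Q(p)$, which is absurd. So the submanifold coincides with $N$ near $p$.

The function $\rho=\sqrt{2F}$ is $1$-Lipschitz, and $|\na\rho|=1$ away from $N$. The integral curves of $-\na\rho$ are geodesics along which $\rho$ decreases at unit rate. If such a curve starts near $N$, or if $M$ is complete, it reaches $N$ after length $\rho$. The remaining claims follow.
\end{proof}

If $m=0$, then $Q=0$ and $g$ is Einstein. If $k=0$, then $|g-Q|^2=n-m=0$ and $g$ is Ricci flat. In Sections 3 and 4 we assume that $k,m\ge1$ and that $N$ is nonempty.

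\section{An identity on the critical set}

Along $N$, the indices $i,j,l,s$ are tangential, $\alpha,\beta,\gamma,\delta$ are normal, and $a,b,c,e$ are arbitrary. The symbol $\na$ always denotes the connection of $M$, and $\na^N$ denotes the induced connection on the tangent and normal bundles of $N$. Put $A^\alpha_{ij}=\la\na_ie_\alpha,e_j\ra$. For a tensor $Y$ on $M$ we have the rule
\begin{equation}\label{E301}
\na_iY_j=\na^N_iY_j+A^\beta_{ij}Y_\beta,\qquad \na_iY_\alpha=\na^N_iY_\alpha-A^\alpha_{ij}Y_j,
\end{equation}
with one such correction for each index. The Gauss, Codazzi and Ricci equations read
\begin{equation}\label{E302}
\begin{gathered}
R^N_{ijls}=R_{ijls}+A^\alpha_{il}A^\alpha_{js}-A^\alpha_{is}A^\alpha_{jl},\qquad
R_{\alpha ijl}=\na^N_lA^\alpha_{ij}-\na^N_jA^\alpha_{il},\\
R^\perp_{ij\alpha\beta}=R_{ij\alpha\beta}+[A^\alpha,A^\beta]_{ij}.
\end{gathered}
\end{equation}
We name the components of the curvature of $M$ as follows:
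\begin{gather*}
C^\alpha_{ijl}=R_{\alpha ijl},\qquad D^\alpha_j=C^\alpha_{iji},\qquad B=(R_{i\alpha\beta\gamma}),\qquad V=(R_{\alpha\beta\gamma\delta}),\\
P^{\alpha\beta}_{ij}=\tfrac12(R_{i\alpha j\beta}+R_{i\beta j\alpha}),\qquad \bar P=P^{\alpha\alpha},\qquad \omega^{\alpha\beta}_{ij}=R_{ij\alpha\beta}.
\end{gather*}
By the first Bianchi identity, $R_{i\alpha j\beta}=P^{\alpha\beta}_{ij}+\frac12\omega^{\alpha\beta}_{ij}$. We regard $A^\alpha$, $P^{\alpha\beta}$ and $\omega^{\alpha\beta}$ as $k\times k$ matrices, and set
\[
S_{\alpha\beta}=\la A^\alpha,A^\beta\ra,\qquad T=A^\alpha A^\alpha,\qquad \Gamma=\sum_{\alpha,\beta}\big|[A^\alpha,A^\beta]\big|^2,\qquad Z=\Rc^N-\lambda g|_N .
\]
We also write $\Rm(A,A)=R_{iljs}A^\alpha_{ij}A^\alpha_{ls}$, and define $\Rm^N(A,A)$ in the same way using $R^N_{iljs}$.

\subsection{Expansion along normal geodesics}

Let $\theta$ be a unit normal vector. In a parallel frame along $\exp(\rho\theta)$, expand
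\[
Q=\Pi+\rho Q_1+\rho^2Q_2+\cdots,\qquad \cR_{ab}:=R_{a\theta b\theta}=(\cR_0+\rho\cR_1+\rho^2\cR_2+\cdots)_{ab}.
\]
By (\ref{E201}) and (\ref{E203}), we have $\tr\cR_r=0$ for $r\ge0$ and $\tr Q_r=0$ for $r\ge1$. We denote the tangential, mixed and normal blocks of a symmetric matrix by the superscripts $\top$, $\times$ and $\perp$. The mixed block is the single $k\times m$ block. Equation (\ref{E202}) says that $\rho Q'=Q-Q^2-\rho^2\cR$. With $E_r=\cR_{r-2}+\sum_{0<q<r}Q_qQ_{r-q}$ and $\cR_{-1}=0$, its coefficient of $\rho^r$ gives
\begin{equation}\label{E303}
(r-1)Q_r^\top=-E_r^\top,\qquad rQ_r^\times=-E_r^\times,\qquad (r+1)Q_r^\perp=-E_r^\perp .
\end{equation}
In particular, $Q_1$ has only a tangential block. Since $X=0$ on $N$, the tensor $\na Q=\na^3F$ is totally symmetric there. So (\ref{E301}) gives
\begin{equation}\label{E304}
\na_\alpha Q_{ij}=\na_iQ_{\alpha j}=A^\alpha_{ij},\qquad Q_1^\top=A^\theta:=\theta_\alpha A^\alpha .
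\end{equation}
Writing $P^\theta=\cR_0^\top=\theta_\alpha\theta_\beta P^{\alpha\beta}$, we next obtain
\begin{equation}\label{E305}
Q_2^\top=-P^\theta-(A^\theta)^2,\qquad Q_2^\times=-\tfrac12\cR_0^\times,\qquad Q_2^\perp=-\tfrac13\cR_0^\perp .
\end{equation}

\begin{lem}\label{lma:second}
The submanifold $N$ is minimal, $\tr Q_2^\top=\frac12|A^\theta|^2$, and
\begin{gather}
R_{i\alpha i\beta}=-\tfrac32S_{\alpha\beta},\qquad R_{\gamma\alpha\gamma\beta}=\tfrac32S_{\alpha\beta},\qquad
R_{iljl}=\lambda\delta_{ij}-\bar P_{ij},\qquad R_{\beta i\beta\alpha}=-D^\alpha_i,\label{E306}\\
Z=-\bar P-T,\qquad \tr Z=\tfrac12|A|^2.\label{E307}
\end{gather}
\end{lem}

\begin{proof}
Minimality is the equation $\tr Q_1=0$. Since $\tr\cR_0^\perp=-\tr P^\theta$, the equation $\tr Q_2=0$ becomes $\frac23\tr P^\theta=-|A^\theta|^2$. This gives the value of $\tr Q_2^\top$ and, by polarization, the first identity in (\ref{E306}). The other three follow from $\Rc=\lambda(g-\Pi)$. The Gauss equation then gives (\ref{E307}).
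\end{proof}

We now turn to the fourth order. By (\ref{E303}), the equation $\tr Q_4=0$ is equivalent to $5\tr E_4^\top+3\tr E_4^\perp=0$. Since $\tr\cR_2^\perp=-\tr\cR_2^\top$, this says
\[
2\tr\cR_2^\top+10\la A^\theta,Q_3^\top\ra+5|Q_2^\top|^2+8|Q_2^\times|^2+3|Q_2^\perp|^2=0 .
\]
Insert $Q_3^\top=-\frac12(\cR_1^\top+A^\theta Q_2^\top+Q_2^\top A^\theta)$ and (\ref{E305}). We arrive at
\begin{equation}\label{E308}
\begin{split}
0={}&\na_\theta\na_\theta R_{i\theta i\theta}-5A^\theta_{ij}\na_\theta R_{i\theta j\theta}\\
&+5|P^\theta|^2+20\tr\big((A^\theta)^2P^\theta\big)+15\tr(A^\theta)^4+2|\cR_0^\times|^2+\tfrac13|\cR_0^\perp|^2 .
\end{split}
\end{equation}

\subsection{The average of the fourth order term}

\begin{prop}[\textbf{Identity on the critical set}]\label{prn:identity}
On $N$ we have
\begin{equation}\label{E309}
\begin{split}
\operatorname{div}^NY={}&\tfrac{15}2|C|^2-3|D|^2-6\lambda|A|^2-15\Rm^N(A,A)-15\la Z,T\ra+9|Z|^2\\
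&+\tfrac{21}4|S|^2+\tfrac{21}{16}\Gamma+6|\tilde P|^2+3|\tilde\omega|^2+3|B|^2+\tfrac12|V|^2,
\end{split}
\end{equation}
where
\[
\tilde P^{\alpha\beta}=P^{\alpha\beta}+\tfrac12(A^\alpha A^\beta+A^\beta A^\alpha),\qquad
\tilde\omega^{\alpha\beta}=\omega^{\alpha\beta}-\tfrac14[A^\alpha,A^\beta].
\]
Here $Y$ is a linear combination, with constant coefficients, of the tangent vector fields
\begin{equation}\label{E310}
A^\alpha_{ij}D^\alpha_j\,e_i,\qquad A^\alpha_{ij}C^\alpha_{ijl}\,e_l,\qquad (\na_lR_{ljij})\,e_i .
\end{equation}
\end{prop}

\begin{proof}
We write $\equiv$ for equality up to the divergence of such a combination. For a four-linear form $W$ on the normal space, let
\[
[\![W(\theta,\theta,\theta,\theta)]\!]=W_{\alpha\alpha\beta\beta}+W_{\alpha\beta\alpha\beta}+W_{\alpha\beta\beta\alpha}.
\]
This is $m(m+2)$ times the mean value over the unit normal sphere. We apply $[\![\cdot]\!]$ to (\ref{E308}), using the abbreviations
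\begin{gather*}
u=\la A^\alpha A^\beta,P^{\alpha\beta}\ra,\qquad v=\la A^\alpha A^\beta,\omega^{\alpha\beta}\ra,\qquad \xi=\tr(A^\alpha A^\beta A^\alpha A^\beta),\\
J_1=A^\alpha_{ij}\na_iR_{\alpha ljl},\qquad J_2=A^\alpha_{ij}\na_lR_{\alpha ijl}.
\end{gather*}
We shall often use two consequences of the second Bianchi identity and (\ref{E204}). At points of $N$,
\begin{gather}
\na_\alpha R_{iljl}=\na_iR_{\alpha ljl}-\na_lR_{\alpha ijl},\label{E311}\\
\na_aR_{abce}=0,\qquad \na_i\na_aR_{abce}=0,\qquad \na_\alpha\na_aR_{abce}=\lambda R_{\alpha bce}.\label{E312}
\end{gather}
The relation (\ref{E311}) may also be differentiated, as it is an instance of a tensor identity on $M$.

\medskip
\emph{Step 1: the algebraic terms.} Directly from the definitions,
\begin{gather*}
[\![|P^\theta|^2]\!]=|\bar P|^2+2|P|^2,\qquad [\![\tr((A^\theta)^2P^\theta)]\!]=\la T,\bar P\ra+2u,\qquad [\![\tr(A^\theta)^4]\!]=2|T|^2+\xi .
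\end{gather*}
By (\ref{E306}) and the first Bianchi identity,
\[
[\![|\cR_0^\times|^2]\!]=|D|^2+\tfrac32|B|^2,\qquad [\![|\cR_0^\perp|^2]\!]=\tfrac94|S|^2+\tfrac32|V|^2 .
\]
So the second line of (\ref{E308}) contributes
\begin{equation}\label{E313}
\mathrm{I}=5|\bar P|^2+10|P|^2+20\la T,\bar P\ra+40u+30|T|^2+15\xi+2|D|^2+3|B|^2+\tfrac34|S|^2+\tfrac12|V|^2 .
\end{equation}

\medskip
\emph{Step 2: the first derivative.} We have
\[
[\![A^\theta_{ij}\na_\theta R_{i\theta j\theta}]\!]=A^\alpha_{ij}\big(\na_\alpha R_{i\beta j\beta}+2\na_\beta R_{i\alpha j\beta}\big).
\]
By (\ref{E304}), $\na_\alpha R_{i\beta j\beta}=-\lambda A^\alpha_{ij}-\na_\alpha R_{iljl}$. By (\ref{E312}), $\na_\beta R_{i\alpha j\beta}=\na_lR_{\alpha ijl}$. With (\ref{E311}) we obtain
\begin{equation}\label{E314}
[\![A^\theta_{ij}\na_\theta R_{i\theta j\theta}]\!]=-\lambda|A|^2-J_1+3J_2 .
\end{equation}

\medskip
\emph{Step 3: the second derivative.} Put $L=\na_\alpha\na_iR_{\alpha jij}$. Lemma~\ref{lma:second} gives $\na_\alpha\na_\alpha Q_{ii}=|A|^2$. So by (\ref{E311}) and (\ref{E312}),
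\begin{align*}
\na_\alpha\na_\alpha R_{i\beta i\beta}&=-\lambda|A|^2-\na_\alpha\na_\alpha R_{ijij}=-\lambda|A|^2-2L,\\
\na_\alpha\na_\beta R_{i\alpha i\beta}&=\lambda R_{\alpha i\alpha i}-L=-\tfrac32\lambda|A|^2-L .
\end{align*}
Therefore
\begin{equation}\label{E315}
[\![\na_\theta\na_\theta R_{i\theta i\theta}]\!]=-4\lambda|A|^2-4L .
\end{equation}
We commute the derivatives in $L$. By (\ref{E312}), $L=-\na_i\na_lR_{ljij}+\mathrm{II}$, where
\[
\mathrm{II}=R_{\alpha i\alpha e}R_{ejij}+R_{\alpha iie}R_{\alpha jej}+R_{\alpha ije}(R_{\alpha eij}+R_{\alpha jie}).
\]
Split each sum over $e$ into its tangential and normal parts. By (\ref{E306}), the first term equals $-\frac32\lambda|A|^2-|\bar P|^2-|D|^2$, and the second equals $-|D|^2-\frac94|S|^2$. The tangential part of the third is $C^\alpha_{ijl}(C^\alpha_{lij}-C^\alpha_{jli})$, which vanishes after relabeling the indices. Its normal part is $-\la P+\frac12\omega,\frac32\omega-P\ra$. Hence
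\begin{equation}\label{E316}
\mathrm{II}=-\tfrac32\lambda|A|^2-|\bar P|^2-2|D|^2-\tfrac94|S|^2+|P|^2-\tfrac34|\omega|^2 .
\end{equation}
Next we apply (\ref{E301}) to the tensor $\na\Rm$. Two of the five corrections vanish, because $A^\beta$ is symmetric and trace-free. The other three give
\[
\na_i\na_lR_{ljij}\equiv A^\beta_{il}\na_\beta R_{ljij}+A^\beta_{il}\na_lR_{\beta jij}+A^\beta_{ij}\na_lR_{lji\beta}=(J_1-J_2)+J_1+J_2 .
\]
So $L\equiv-2J_1+\mathrm{II}$. Combining this with (\ref{E308}) and (\ref{E313})--(\ref{E315}), we find
\begin{equation}\label{E317}
0\equiv\lambda|A|^2+13J_1-15J_2-4\,\mathrm{II}+\mathrm{I}.
\end{equation}

\medskip
\emph{Step 4: the terms $J_1$ and $J_2$.} By (\ref{E301}) and minimality,
\begin{align*}
\na_iR_{\alpha ljl}&=\na^N_iD^\alpha_j-A^\alpha_{is}R_{sljl}+A^\beta_{il}R_{\alpha\beta jl}+A^\beta_{ij}R_{\alpha l\beta l}+A^\beta_{il}R_{\alpha lj\beta},\\
\na_lR_{\alpha ijl}&=\na^N_lC^\alpha_{ijl}-A^\alpha_{ls}R_{sijl}+A^\beta_{li}R_{\alpha\beta jl}+A^\beta_{lj}R_{\alpha i\beta l}.
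\end{align*}
The Codazzi equation gives $\na_i^NA^\alpha_{ij}=D^\alpha_j$ and $C^\alpha_{ijl}\na^N_lA^\alpha_{ij}=\frac12|C|^2$. Contracting the two lines above with $A^\alpha_{ij}$, we obtain term by term
\begin{align*}
J_1&\equiv-|D|^2-\big(\lambda|A|^2-\la T,\bar P\ra\big)+v-\tfrac32|S|^2+\big(\tfrac12v-u\big),\\
J_2&\equiv-\tfrac12|C|^2+\Rm(A,A)+v+\big(u+\tfrac12v\big).
\end{align*}
Substituting these, (\ref{E313}) and (\ref{E316}) into (\ref{E317}) yields
\begin{equation}\label{E318}
\begin{split}
0\equiv{}&\tfrac{15}2|C|^2-3|D|^2-6\lambda|A|^2-15\Rm(A,A)+\big(9|\bar P|^2+33\la T,\bar P\ra\big)+\big(6|P|^2+12u\big)\\
&+\big(3|\omega|^2-3v\big)+30|T|^2+15\xi-\tfrac{39}4|S|^2+3|B|^2+\tfrac12|V|^2 .
\end{split}
\end{equation}

\medskip
\emph{Step 5: completing the squares.} Note that $\Gamma=2|T|^2-2\xi$. By the Gauss equation and (\ref{E307}),
\begin{align*}
\Rm(A,A)&=\Rm^N(A,A)-|S|^2+\xi,\\
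9|\bar P|^2+33\la T,\bar P\ra&=9|Z|^2-15\la Z,T\ra-24|T|^2,\\
6|P|^2+12u&=6|\tilde P|^2-6|T|^2+\tfrac32\Gamma,\\
3|\omega|^2-3v&=3|\tilde\omega|^2-\tfrac3{16}\Gamma .
\end{align*}
When these are inserted into (\ref{E318}), the terms $|T|^2$ and $\xi$ cancel and we get (\ref{E309}).
\end{proof}

\subsection{Two consequences}

\begin{prop}\label{prn:low}
If $\lambda>0$, $k\le3$ and $N$ is closed, then $A\equiv0$.
\end{prop}

\begin{proof}
If $k=1$, this is minimality. Let $k=2$ or $3$. By the Cauchy-Schwarz inequality, $|D|^2\le\frac{k-1}2|C|^2\le|C|^2$. So integrating (\ref{E309}) gives $\int_N\Phi\le0$, where
\[
\Phi=-6\lambda|A|^2-15\Rm^N(A,A)-15\la Z,T\ra+9|Z|^2+\tfrac{21}4|S|^2+\tfrac{21}{16}\Gamma .
\]
It suffices to show that $\Phi\ge\frac32\lambda|A|^2$.

Let $k=2$. By (\ref{E307}), $Z=\frac14|A|^2g|_N$ and the Gauss curvature of $N$ is $\kappa=\lambda+\frac14|A|^2$. Since each $A^\alpha$ is trace-free, $\Rm^N(A,A)=-\kappa|A|^2$. Hence
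\[
\Phi\ge9\lambda|A|^2+\Big(\tfrac{15}4-\tfrac{15}4+\tfrac98\Big)|A|^4\ge9\lambda|A|^2 .
\]

Let $k=3$. The Weyl tensor of $N$ vanishes, so
\[
\Rm^N(A,A)=-2\la\Rc^N,T\ra+\tfrac12R^N|A|^2=-\tfrac12\lambda|A|^2-2\la Z,T\ra+\tfrac14|A|^4 .
\]
Let $Z^\circ$ and $T^\circ$ be the trace-free parts of $Z$ and $T$. Since $\tr Z=\frac12|A|^2$ and $\tr T=|A|^2$, we have
\begin{align*}
\Phi&=\tfrac32\lambda|A|^2+15\la Z^\circ,T^\circ\ra+9|Z^\circ|^2-\tfrac12|A|^4+\tfrac{21}4|S|^2+\tfrac{21}{16}\Gamma\\
&\ge\tfrac32\lambda|A|^2-\tfrac{25}4|T^\circ|^2-\tfrac12|A|^4+\tfrac{21}4|S|^2+\tfrac{21}{16}\Gamma .
\end{align*}
Every trace-free $3\times3$ matrix $H$ satisfies $\tr H^4=\frac12(\tr H^2)^2$. Take $H=A^\theta$ and apply $[\![\cdot]\!]$ to get $2|T|^2+\xi=\frac12|A|^4+|S|^2$. As $\xi=|T|^2-\frac12\Gamma$, this means
\[
|T^\circ|^2=\tfrac13|S|^2+\tfrac16\Gamma-\tfrac16|A|^4 .
\]
Consequently,
\[
\Phi\ge\tfrac32\lambda|A|^2+\tfrac{13}{24}|A|^4+\Big(\tfrac{21}4-\tfrac{25}{12}\Big)|S|^2+\Big(\tfrac{21}{16}-\tfrac{25}{24}\Big)\Gamma\ge\tfrac32\lambda|A|^2 .\qedhere
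\]
\end{proof}

The second consequence is pointwise and holds for all $k$ and $\lambda$.

\begin{prop}\label{prn:Einstein}
Suppose that $A=0$ on an open set $U\subset N$. Then $\Rc^N=\lambda g|_N$ on $U$, and the normal bundle is flat over $U$.
\end{prop}

\begin{proof}
On $U$, the first two vector fields in (\ref{E310}) vanish. The third has components $\na^N_l\Rc^N_{li}=\frac12\na_i^NR^N$, which vanish by (\ref{E307}). Also $C=0$ and $D=0$ by the Codazzi equation. So (\ref{E309}) reduces to
\[
9|Z|^2+6|P|^2+3|\omega|^2+3|B|^2+\tfrac12|V|^2=0 .
\]
In particular $Z=0$ and $R^\perp=\omega=0$.
\end{proof}

\section{Solitons with a totally geodesic critical set}

This section is devoted to the following local statement.

\begin{thm}[\textbf{Local rigidity}]\label{thm:local}
If $A=0$ on a nonempty open subset of $N$, then $\na\Rc\equiv0$ on $M$.
\end{thm}

Let $U$ be a small ball in this open subset. By Proposition~\ref{prn:Einstein}, there is a parallel orthonormal normal frame $(e_\alpha)$ over $U$. The map $(x,y)\mapsto\exp_x(y^\alpha e_\alpha)$ identifies a neighborhood of $U\times\{0\}$ in $U\times\R^m$ with an open subset of $M$. In these coordinates
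\[
\rho=|y|,\qquad F=\tfrac12|y|^2,\qquad X=y^\alpha\partial_\alpha .
\]
Let $g_0=g|_U+|dy|^2$ and $h=g-g_0$. The vector field $X$ is the gradient of $F$ for both metrics, and $U$ is Einstein with constant $\lambda$. Therefore
\begin{equation}\label{E401}
h(X,\cdot)=0,\qquad \Rc(g)=\lambda\big(g-\tfrac12\mathcal L_Xg\big),\qquad \Rc(g_0)=\lambda\big(g_0-\tfrac12\mathcal L_Xg_0\big).
\end{equation}
We use $g_0$-orthonormal frames $(e_i,\partial_\alpha)$ with $e_i$ independent of $y$, and write
\[
h=\begin{pmatrix}a&b\\ b^t&c\end{pmatrix},\qquad \varphi=\tfrac12\log\det(I+a).
\]
Norms are taken with respect to $g_0$, the vector field $X$ differentiates matrices entry by entry, and $\Delta_y$ is the Euclidean Laplacian in $y$.

We say that a smooth quantity is $O(\rho^r)$ if all its $y$-derivatives of order less than $r$ vanish along $U$. Derivatives in $x$ preserve this order, and derivatives in $y$ lower it by one. Since $A=0$ and the frame is parallel, $h=O(\rho^2)$.

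Suppose that $h$ does not vanish to infinite order along $U$. Then
\[
h=h_d+O(\rho^{d+1})\qquad\text{for some }d\ge2,
\]
where $h_d$ is a homogeneous polynomial of degree $d$ in $y$ whose coefficients do not all vanish identically on $U$. Denote its blocks by $a_d,b_d,c_d$. The next three lemmas will lead to a contradiction.

\begin{lem}[\textbf{Radial equation}]\label{lma:radial}
We have $\tr a=O(\rho^{2d})$, $\tr c=O(\rho^{2d})$ and $\varphi=\varphi_{2d}+O(\rho^{2d+1})$, where
\begin{equation}\label{E402}
2d\,\varphi_{2d}=\frac{d^2}8\big(|a_d|^2+|c_d|^2\big)+\frac{(d+1)^2}4|b_d|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $G=I+h$ be the matrix of $g$, and let $H=G^{-1}X(G)$. Let $\Pi$ be the constant projection onto the $y$-directions. The matrix of $\mathcal L_Xg$ is $X(G)+\Pi G+G\Pi$. So the endomorphism $Q$ has matrix
\[
Q=\tfrac12\big(H+G^{-1}\Pi G+\Pi\big).
\]
The equation $\tr Q=m$ gives $\tr H=0$, hence $\det G=1$. The equation $\tr Q^2=m$ becomes
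\[
\tfrac14\tr H^2+\tr(\Pi H)+\tfrac12\big(\tr(G^{-1}\Pi G\Pi)-m\big)=0 .
\]
Expand $G^{-1}=I-h+h^2-\cdots$ and $2\varphi=\tr a-\frac12|a|^2+\cdots$. Up to errors $O(\rho^{2d+1})$, we find
\begin{gather*}
\tr H^2=d^2\big(|a_d|^2+2|b_d|^2+|c_d|^2\big),\qquad \tr(G^{-1}\Pi G\Pi)-m=|b_d|^2,\\
-\tr(\Pi H)=\tr\big((I-\Pi)H\big)=X(\tr a)-\la a,Xa\ra-\la b,Xb\ra=2X\varphi-d|b_d|^2 .
\end{gather*}
It follows that
\[
2X\varphi=\tfrac14d^2\big(|a_d|^2+|c_d|^2\big)+\tfrac12(d+1)^2|b_d|^2+O(\rho^{2d+1}).
\]
Since $\varphi=0$ on $U$, we get $\varphi=O(\rho^{2d})$ and (\ref{E402}). Hence $\tr a=O(\rho^{2d})$. As $\det G=1$, the same holds for $\tr c$.
\end{proof}

Subtracting the last two equations of (\ref{E401}) gives
\begin{equation}\label{E403}
\Rc'(h)-\lambda\big(h-\tfrac12\mathcal L_Xh\big)=O(\rho^{2d-2}),
\end{equation}
where, with all derivatives taken with respect to $g_0$,
\[
\Rc'(h)_{pq}=\tfrac12\big(\na_r\na_ph_{rq}+\na_r\na_qh_{rp}-\Delta h_{pq}-\na_p\na_q\tr h\big)
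\]
is the linearized Ricci tensor. Below, $\la\cdot\ra_\rho$ denotes the mean value over the sphere $|y|=\rho$ with $x$ fixed. We put $\Omega_{i\alpha\beta}=\partial_\alpha(b_d)_{i\beta}-\partial_\beta(b_d)_{i\alpha}$.

\begin{lem}[\textbf{Mixed equation}]\label{lma:mixed}
We have
\begin{equation}\label{E404}
\big\la|\Omega|^2\big\ra_1=2(d+1)(2d+m-2)\big\la|b_d|^2\big\ra_1 .
\end{equation}
\end{lem}

\begin{proof}
The part of degree $d-2$ of the mixed block of (\ref{E403}) is $\partial_\alpha\Omega_{i\alpha\beta}=0$. Since $y^\alpha b_{i\alpha}=0$, we have $y^\alpha\Omega_{i\alpha\beta}=(d+1)(b_d)_{i\beta}$. Integration by parts over the unit ball of $\R^m$ gives
\[
\int_{|y|\le1}|\Omega|^2=2\int_{|y|\le1}\Omega_{i\alpha\beta}\,\partial_\alpha(b_d)_{i\beta}=2(d+1)\int_{|y|=1}|b_d|^2 .
\]
The function $|\Omega|^2$ is homogeneous of degree $2d-2$, so (\ref{E404}) follows.
\end{proof}

\begin{lem}[\textbf{Tangential equation}]\label{lma:tangential}
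We have
\begin{equation}\label{E405}
2d(2d+m-2)\la\varphi_{2d}\ra_1=\tfrac14\big\la|\Omega|^2\big\ra_1 .
\end{equation}
\end{lem}

\begin{proof}
Let $\bar h$ be the average of the pull-backs of $h$ under the action of $O(m)$ on $y$, with blocks $\bar a,\bar b,\bar c$. We first show that
\begin{equation}\label{E406}
\bar h=O(\rho^{2d}).
\end{equation}
The tensor $\bar h$ is invariant and satisfies $\bar h(X,\cdot)=0$. Hence $\bar b=0$, and $\bar c$ is a multiple of the metric of the spheres $|y|=\rho$. So $\bar c=O(\rho^{2d})$ by Lemma~\ref{lma:radial}. The left side of (\ref{E403}) commutes with $O(m)$, so $\bar h$ also satisfies (\ref{E403}). The tangential block of this equation has the form
\[
\Delta_y\bar a=\lambda X\bar a+\mathcal P(\bar a,\bar c)+O(\rho^{2d-2}),
\]
where $\mathcal P$ is a linear differential operator in $x$ alone. The block $\bar a$ is radial in $y$. Suppose that its lowest order term is $\bar a_r(x)\rho^r$ with $2\le r<2d$. Then the terms of degree $r-2$ give $r(r+m-2)\bar a_r=0$, a contradiction. This proves (\ref{E406}).

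Now consider the function
\[
\mathcal K=\big((I+a)^{-1}\big)_{ij}\Rc(g)(e_i,e_j).
\]
By (\ref{E401}) and Lemma~\ref{lma:radial},
\begin{equation}\label{E407}
\mathcal K-k\lambda=-\lambda X\varphi=O(\rho^{2d}).
\end{equation}
On the other hand, $\mathcal K-k\lambda$ is a differential expression in $h$ which vanishes when $h=0$. Expand it in $h$ and its first two covariant derivatives with respect to $g_0$. Each monomial contains at most two derivatives in total. We divide the monomials into three groups.

The nonlinear monomials with at most one $y$-derivative are $O(\rho^{2d-1})$.

The linear monomials with at most one $y$-derivative form an $O(m)$-invariant linear operator. Its spherical mean depends only on $\bar h$, and so it is $O(\rho^{2d-1})$ by (\ref{E406}).

The monomials with two $y$-derivatives contain no $x$-derivative and no curvature of $g_0$. Their sum is therefore the value of $\mathcal K$ for the metric on $\R^k\times\R^m$ obtained by freezing $x$ in the matrix $I+h$. For this metric the translations of $\R^k$ are isometries. The Kaluza-Klein formula for the Ricci curvature (cf.~\cite[Chapter 9]{Besse}) expresses the sum as
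\[
-\Delta\varphi+\tfrac14|\mathcal F|^2 .
\]
Here $\mathcal F=d_y\big((I+a)^{-1}b\big)$ is the curvature of the horizontal distribution, and the Laplacian and the norm are those of the frozen metric. Since $\varphi=O(\rho^{2d})$, this sum equals $-\Delta_y\varphi_{2d}+\frac14|\Omega|^2+O(\rho^{2d-1})$.

Take the spherical mean of (\ref{E407}) and read off the coefficient of $\rho^{2d-2}$. We obtain $\la\Delta_y\varphi_{2d}\ra_1=\frac14\la|\Omega|^2\ra_1$. Since $\varphi_{2d}$ is homogeneous of degree $2d$, this is (\ref{E405}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Equations (\ref{E404}) and (\ref{E405}) give $2d\la\varphi_{2d}\ra_1=\frac12(d+1)\la|b_d|^2\ra_1$. Comparing this with (\ref{E402}), we see that at every point of $U$,
\[
\frac{d^2}8\big\la|a_d|^2+|c_d|^2\big\ra_1+\frac{d^2-1}4\big\la|b_d|^2\big\ra_1=0 .
\]
As $d\ge2$, it follows that $h_d=0$, contrary to the choice of $d$.

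Thus $g-g_0$ vanishes to infinite order along $U$. The Ricci tensor of $g_0$ is parallel, so the tensor $\na\Rc$ of $g$ also vanishes to infinite order along $U$. By Theorem~\ref{thm:analytic} and the connectedness of $M$, it vanishes identically.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Lemma~\ref{lma:critical}, $N$ is a nonempty submanifold of dimension $k$. If $k,m\ge1$, minimality and (\ref{E101}) are contained in Lemma~\ref{lma:second}. Otherwise they are trivial. The critical set of a rigid soliton is clearly totally geodesic.

Conversely, suppose that $A=0$ on a nonempty open subset of $N$. Then $Q=g-\Rc/\lambda$ is parallel, by Theorem~\ref{thm:local} if $k,m\ge1$, and by the remark at the end of Section 2 otherwise. Being a projection of rank $m$ along $N$, it is such a projection everywhere. By the de Rham theorem, the universal cover splits as $M_1^k\times M_2^m$, with $Q=0$ on $M_1$ and $Q=g$ on $M_2$. Hence $M_1$ is Einstein with constant $\lambda$. Since $X=QX$, the function $F$ depends only on the second factor. It satisfies $\Hess F=g$ there and has minimum value $0$. So $M_2=\R^m$ and $F=\frac12|y|^2$, that is, the soliton is rigid.
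\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Here $\lambda=\frac12$, so $k=2R\le3$. By Theorem~\ref{thm:growth}, $f$ is proper, and therefore $N$ is closed. If $k,m\ge1$, Proposition~\ref{prn:low} shows that $A\equiv0$. If $k=0$ or $m=0$, this is trivial. By Theorem~\ref{thm:2}, the universal cover is $M_1^k\times\R^{n-k}$, where $M_1$ is simply connected and Einstein with constant $\frac12$. So $M_1$ is a point, a round $S^2$ or a round $S^3$. The deck group preserves $f$ and thus acts freely on the compact set $M_1\times\{0\}$. Hence it is finite, and it is trivial if $k=0$.
\end{proof}

When $m=1$, the second identity in (\ref{E306}) gives $S=0$, and Theorem~\ref{thm:2} applies. Together with Theorem~\ref{thm:1}, this recovers Conjecture~\ref{cje:Cao} in all dimensions $n\le5$.

\begin{proof}[Proof of Corollary~\ref{cor:1}]
We may assume that $k,m\geq1$, and we verify the criterion of Theorem~\ref{thm:2}.

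In case (a), $\Hess f=\lambda g-\Rc$ commutes with the complex structure $J$. So $J\na f$ is a Killing field, and its zero set $N$ is totally geodesic.

In case (b), $Q\ge0$ near a point of $N$. Since $Q^\top=\rho A^\theta+O(\rho^2)$, we get $A^\theta\ge0$ for every $\theta$ on an open subset of $N$. As $A^\theta$ is trace-free, it vanishes.

In case (c), (\ref{E306}) gives $0\le R_{i\alpha i\alpha}=-\frac32|A|^2$ on an open subset of $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
If the statement fails, there are shrinkers $(M_i,p_i,g_i,f_i)$, none of them isometric to a model, which satisfy the hypotheses with $\epsilon_i\to0$. Normalize $f_i$ as in Theorem~\ref{thm:growth}. That theorem gives a lower bound for $|B(p_i,1)|$ and locally uniform bounds for $f_i$. Shi's estimates, applied to the associated Ricci flows, bound all derivatives of the curvature. So a subsequence converges in the pointed smooth Cheeger-Gromov topology to a Ricci shrinker $(M_\infty,p_\infty,g_\infty,f_\infty)$.

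The scalar curvature of the limit is a constant $c\le\frac32$ on $B(p_\infty,1)$, and hence everywhere by Theorem~\ref{thm:analytic}. By Theorem~\ref{thm:1}, the limit is $\R^n$ or a finite quotient of $S^k\times\R^{n-k}$ with $k\in\{2,3\}$. The second case contradicts Theorem~\ref{thm:isolated}. In the first case, the growth estimates of Theorem~\ref{thm:growth} allow us to pass to the limit in $\int e^{-f_i}dv$. So $\mu(g_i,1)\to0$, and $M_i$ is flat for large $i$ by Theorem~\ref{thm:Yokota}. This is again a contradiction.
\end{proof}

\section{Further Questions}

By Theorem~\ref{thm:2}, Conjecture~\ref{cje:Cao} is equivalent to a positive answer to the following question.

\begin{quest}
On a Ricci shrinker with constant scalar curvature, is the critical set of the potential always totally geodesic?
\end{quest}

By (\ref{E101}), it would be enough to prove that $\int_NR^N\le\frac k2|N|$. For $k\ge4$, the term $\Rm^N(A,A)$ in (\ref{E309}) contains the Weyl tensor of $N$, over which we have no control. Some further input, possibly from the geometry at infinity, seems to be needed.

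The proof of Proposition~\ref{prn:low} uses both the compactness of $N$ and the sign of $\lambda$.

\begin{quest}
Is every complete expanding gradient Ricci soliton with $R\equiv2\lambda$ or $R\equiv3\lambda$ rigid?
\end{quest}

Finally, the curvature bound in Corollary~\ref{cor:2} serves to obtain a smooth limit. Without it the limit may be singular, and one has to understand which singular shrinkers can be approximated by smooth ones. This is the problem raised in~\cite[Question 6.4]{LW17}.

\end{document}
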